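\documentclass[reprint,onecolumn,amsmath,amssymb,aps]{revtex4-2}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\pr}[1]{|#1\rangle\langle #1|}

\begin{document}

\title{Thermal shift of the vortex transitions in rotating Bose-Einstein condensates via two-sided free energy bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The free energy of a rotating, harmonically trapped Bose gas is derived from the many-body Hamiltonian with an error $O(N^{1/2})$. The result holds in the Gross-Pitaevskii limit, at any repulsive coupling and any positive condensate fraction, with no assumption on the vortex pattern. It proves Stringari's temperature-rotation phase diagram at leading order and gives the first correction to it. A transition between structures with distinct chemical potentials $\mu_A$ and $\mu_B$ lies below his temperature by $\zeta(2)(\mu_A+\mu_B)/6\zeta(3)$. A vortex-free condensate separates the vortex phases from the condensation line. We also prove that the free energy estimator used in recent complex Langevin simulations omits two thirds of the condensate kinetic energy. This bias alone roughly halves the apparent critical rotation frequency.
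\end{abstract}

\maketitle

\section{Introduction}

Dilute Bose-Einstein condensates acquire quantized vortices when they are stirred~\cite{madison,abo} or grown from a rotating thermal cloud~\cite{haljan}. At zero temperature, Gross-Pitaevskii (GP) theory describes the equilibrium pattern through a sequence of level crossings in the rotation frequency $\Omega$~\cite{aftalion}.

Stringari~\cite{stringari} extended this picture to finite temperature by inserting the ideal-gas condensate number into the GP critical frequency. He also argued that the leading interaction corrections to this rule cancel. Later Popov~\cite{mizushima,simula} and classical-field~\cite{bereta} calculations include fluctuations approximately. Keithley, Delaney and Fredrickson~\cite{kdf} sampled the full field theory by the complex Langevin method. They reported a critical frequency near half of Stringari's and tentatively attributed the difference to quantum fluctuations. They asked whether his assumptions hold, and whether the vortex and condensation boundaries meet at a tricritical point.

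Existing theorems do not settle these questions. Lieb and Seiringer~\cite{ls} derived the rotating GP energy at $T=0$ with error $o(N)$. Without rotation this error has been reduced to $O(1)$~\cite{nnrt,bss}. At temperatures comparable to the critical one, the closest result is that of Deuchert, Seiringer and Yngvason~\cite{dsy}, which has no rotation and error $o(N)$. The first thermal correction to a vortex boundary requires an error $o(N^{2/3})$.

Here we reach $O(N^{1/2})$, with rotation, using variational bounds that have no sign problem. As in Ref.~\cite{ls}, coherent states are used for finitely many modes. We introduce them through a measurement, an idea familiar from quantum de Finetti theorems~\cite{ckmr}. The completed square in the lower bound and the pair kernel in the upper bound are adapted from Nam, Napi\'orkowski, Ricaud and Triay~\cite{nnrt}, who build on Ref.~\cite{bfs}. The measurement removes their small-coupling condition and allows degenerate vortex patterns.

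We then construct the phase diagram through relative order $N^{-1/3}$ and find that the correction discussed by Stringari does not cancel. Finally, we evaluate the estimator of Ref.~\cite{kdf} in the exact Gibbs state and identify its bias.

\section{Analytical Methods}

\subsection{Model}

We set $\hbar$, $k_B$, the mass and the radial trap frequency to one. The Hamiltonian of $N$ bosons in the rotating frame is
\begin{equation}
H=\sum_i h_i+\sum_{i<j}v(r_i-r_j),\qquad h=-\tfrac12\nabla^2+U-\Omega L_z,\qquad U=\tfrac{\kappa}{2}(x^2+y^2+\lambda^2z^2).
\end{equation}
The factor $\kappa$ serves only to take a derivative, and equals one in all applications. The operator $h$ is a sum of oscillators with frequencies $\omega_{1,2}=\sqrt\kappa\mp\Omega$ and $\omega_3=\sqrt\kappa\,\lambda$. The canonical Gibbs state is $\Gamma$, its one-body density matrix is $\gamma_\Gamma$, and $F=-T\ln\Tr e^{-H/T}$.

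We take $v(r)=a^{-2}v_1(r/a)$, where $v_1\ge0$ is fixed, bounded, radial and compactly supported, with unit scattering length. The contact coupling is $g=4\pi a$. Let $f=1-w$ solve $(-\nabla^2+v)f=0$ with $f\to1$ at infinity. Then $0\le f\le1$ and~\cite{lssy}
\begin{equation}\label{scat}
w=\frac{1}{4\pi|r|}*(vf),\qquad w\le\frac a{|r|},\qquad|\nabla w|\le\frac a{|r|^2},\qquad \int vf=\int\left(|\nabla w|^2+vf^2\right)=g .
\end{equation}
With $\varpi=\omega_1\omega_2\omega_3$, define
\begin{equation}
N_T=\frac{\zeta(3)T^3}{\varpi},\qquad N_0=N-N_T,\qquad\chi=\frac{\zeta(2)T^2}{\varpi},\qquad F_T=-\frac{\zeta(4)T^4}{\varpi}+\frac{\chi}{24}\sum_i\omega_i^2 .
\end{equation}

\emph{Throughout, $N\to\infty$ with $T>0$, while $Na$, $N_0/N$ and the $\omega_i$ stay in compact subsets of $(0,\infty)$.} Constants $C,c$ and error terms are uniform in this regime. In particular $T\le CN^{1/3}$, and $T$ may tend to zero arbitrarily fast.

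We can write $h=\frac12(-i\nabla-\Omega\hat z\times r)^2+U_\Omega$ with $U_\Omega\ge0$. The diamagnetic inequality therefore gives
\begin{equation}\label{dia}
|e^{-th}(r,r')|\le(2\pi t)^{-3/2}e^{-|r-r'|^2/2t},\qquad|h^{-1}(r,r')|\le\frac1{2\pi|r-r'|},\qquad|(h+1)^{-2}(r,r')|\le C .
\end{equation}
Also, $h$ commutes with and is comparable to the nonrotating oscillator. Hence the \emph{energy norm} $\|h^{1/2}u\|$ controls $\|u\|_{H^1}$, and $\|hu\|$ controls $\|u\|_{H^2}$ and $\|u\|_\infty$.

\subsection{Thermal traces}

For a one-body operator $B>0$, write $\nu(B)=(e^{B/T}-1)^{-1}$ and $\Theta(B)=T\Tr\ln(1-e^{-B/T})$.

\begin{lemma}\label{traces}
Let $B=h-\mu+Y\ge1$ with $|\mu|,\|Y\|\le C$. Then the spatial density of $\nu(B)$ is at most $CT^{3/2}$. If the trace norm of $Y$ is also at most $C$, then
\begin{equation}
\Theta(B)=F_T-\mu N_T-\tfrac12\chi\mu^2+O(N^{1/2}),\qquad\Tr\nu(B)=N_T+\chi\mu+O(N^{1/2}),
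\end{equation}
and $\Tr\nu(B)[1+\nu(B)]\le CN$.
\end{lemma}

\begin{proof}
Since $B\ge1$ and $B-h$ is bounded, $B\ge ch$ and $B^2\ge ch^2$. Using $e^x-1\ge x+x^2/2$ and operator monotonicity of the inverse,
\[
\nu(B)\le\frac{CT^2}{h^2+Th}=CT\int_0^\infty e^{-th}(1-e^{-tT})\,dt .
\]
Equation~(\ref{dia}) gives the density bound.

Next, $\Tr e^{-th}=\prod_i[2\sinh(t\omega_i/2)]^{-1}$. For $t\le1$, Duhamel's formula shows that $Y$ changes the heat trace by $O(t)$. For $t\ge1$ we have $\Tr e^{-tB}\le Ce^{-t}$. Thus
\[
\Tr e^{-tB}=\frac1\varpi\Big[\frac1{t^3}+\frac\mu{t^2}+\Big(\frac{\mu^2}2-\frac{\sum_i\omega_i^2}{24}\Big)\frac1t\Big]+O\big(\min\{1,t^{-1}\}\big).
\]
If only the first two terms are kept, the error is $O(\min\{t^{-1},t^{-2}\})$. Put $t=j/T$ and sum over $j\ge1$, with weights $-T/j$ for $\Theta$ and $1$ for $\Tr\nu$. Both errors are $O(T\ln(2+T))$. The last claim follows with weights $j$ from $\Tr e^{-tB}\le Ct^{-3}$.
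\end{proof}

\subsection{Quadratic Hamiltonians}

For a state on Fock space with field operator $\hat\Psi$ and entropy $S$, put $b=\hat\Psi-\av{\hat\Psi}$. Its centered moments are $\gamma(r,r')=\av{b^\dagger(r')b(r)}$ and $\alpha(r,r')=\av{b(r)b(r')}$. We identify kernels with operators and denote complex conjugation by a bar. The moments obey
\begin{equation}\label{adm}
\begin{pmatrix}\gamma&\alpha\\ \alpha^\dagger&1+\bar\gamma\end{pmatrix}\ge0 .
\end{equation}
Conversely, every trace-class $\gamma$ and symmetric $\alpha$ obeying Eq.~(\ref{adm}) belong to a centered Gaussian state (see Ref.~\cite{nnrt}, Sec.~2).

\begin{lemma}\label{quad}
Let $B\ge1$ with $\Tr e^{-tB}<\infty$ for all $t>0$. Let $K,k$ be symmetric Hilbert-Schmidt kernels.

(a) Suppose $V$ is bounded, $0\le V\le B$, and $\left(\begin{smallmatrix}V&K\\K^\dagger&\bar V\end{smallmatrix}\right)\ge0$. Then every state with $\Tr B\gamma<\infty$ satisfies
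\begin{equation}
\Tr(B+V)\gamma+\mathrm{Re}\Tr K^\dagger\alpha-TS\ge\Theta(B)-\tfrac14\Tr K^\dagger B^{-1}K .
\end{equation}

(b) If $\Tr Bkk^\dagger<\infty$, there is a centered Gaussian state with $\gamma=\nu(B)+kk^\dagger$ and $\alpha=k$. It satisfies $TS\ge\Tr B\nu(B)-\Theta(B)$.
\end{lemma}

\begin{proof}
First keep only the lowest $J$ modes of $B$. We use a form of the monotonicity of symplectic eigenvalues~\cite{bhatia}. Suppose
\[
\mathcal V^\dagger\,\mathrm{diag}(\epsilon,\epsilon')\,\mathcal V\ge\mathrm{diag}(Z,0),
\]
where $\mathcal V$ preserves the form $\|X_1\|^2-\|X_2\|^2$ on $\mathbb C^J\oplus\mathbb C^J$ and $0\le\epsilon_1\le\dots\le\epsilon_J$. Then $\epsilon_j$ is at least the $j$th lowest eigenvalue of $Z$. Indeed, on the span of the first $j$ columns of $\mathcal V^{-1}$ the form is positive definite, so $X\mapsto X_1$ is injective there. On that span $\av{X_1,ZX_1}\le\epsilon_j(\|X_1\|^2-\|X_2\|^2)\le\epsilon_j\|X_1\|^2$, and the min-max principle applies.

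(a) Displace the state so that $\av{\hat\Psi}=0$. By the Gibbs variational principle, the left side is at least the free energy $E_0+T\sum_j\ln(1-e^{-\epsilon_j/T})$ of a quadratic Hamiltonian. The matrix of that Hamiltonian dominates $\mathrm{diag}(B,\bar B)>0$. It is therefore diagonalized by a Bogoliubov transformation, and its frequencies $\epsilon_j$ dominate the eigenvalues of $B$. To bound the ground state energy $E_0$, trace Eq.~(\ref{adm}) against
\[
\begin{pmatrix}B&K/2\\K^\dagger/2&K^\dagger B^{-1}K/4\end{pmatrix}\ge0 .
\]
The hypotheses imply $K^\dagger B^{-1}K\le\bar V$, by a Schur complement. Hence $E_0\ge-\frac14\Tr K^\dagger B^{-1}K$.

(b) The matrix in Eq.~(\ref{adm}) dominates $\mathrm{diag}(\nu(B),0)$, so the state exists. Its quasiparticle occupations dominate the eigenvalues of $\nu(B)$, and the entropy increases with each occupation.

Finally let $J\to\infty$. The terms containing $V$ and $K$ converge. The discarded modes have entropy at most $\sum_{j>J}[B_j\gamma_{jj}-\ln(1-e^{-B_j})]$, which tends to zero. The entropy of the retained modes thus converges to $S$, by subadditivity and the Araki-Lieb inequality.
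\end{proof}

\subsection{Coherent state measurement}

Let $P$ project onto $h\le\Lambda$, with $\Lambda$ a constant chosen below. Its rank $d$ is bounded. Put $Q=1-P$ and $D=\sqrt2P+Q$.

Starting from $\Gamma$, mix each of the $d$ low modes $c_j$ with an auxiliary vacuum mode $\tilde c_j$ on a balanced beam splitter. Measure the outputs $c_j^+=(c_j+\tilde c_j)/\sqrt2$ in the coherent state basis, with outcome $z\in\mathbb C^d$. The outputs $c_j^-=(c_j-\tilde c_j)/\sqrt2$ and the $Q$ modes are left in a state $\Gamma_z$. We regard it as a state on the original Fock space, with centered moments $\gamma_z,\alpha_z$. Define the \emph{condensate field} $\phi_z=D\av{\hat\Psi}_z$, and write $\EE$ for the average over $z$.

\begin{lemma}\label{measure}
We have $\gamma_\Gamma=\EE(\pr{\phi_z}+D\gamma_zD)$ and
\begin{equation}\label{energy}
\av H_\Gamma\ge\EE\Big[\av{\phi_z,h\phi_z}+\Tr hD\gamma_zD+\frac12\iint v\,\big|\phi_z\otimes\phi_z+D\alpha_z\bar D\big|^2\Big].
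\end{equation}
With $N_z=\|\phi_z\|^2+\Tr D\gamma_zD$, we also have $N_z\le2N$ and
\begin{equation}\label{costs}
\EE\Tr P\gamma_z\le d,\qquad\EE(N_z-N)^2\le N,\qquad S(\Gamma)\le\EE S(\Gamma_z)+4d\ln(N+1).
\end{equation}
\end{lemma}

\begin{proof}
Since $\sqrt2c_j^-=c_j-\tilde c_j$ and $\tilde c_j$ is in its vacuum, the normally ordered moments of $D\hat\Psi$ in $\EE\Gamma_z$ equal those of $\hat\Psi$ in $\Gamma$. This gives the formula for $\gamma_\Gamma$. It also gives Eq.~(\ref{energy}), on applying $\av{X^\dagger X}_z\ge|\av X_z|^2$ to $X=(D\hat\Psi)(r)(D\hat\Psi)(r')$.

Moments of $z$ are antinormally ordered moments of $c^+$. Therefore
\[
\EE\av{(c_j^--z_j)^\dagger(c_j^--z_j)}_z=\av{(c_j^--c_j^+)^\dagger(c_j^--c_j^+)}+1=1 .
\]
Replacing $z_j$ by $\av{c_j^-}_z$ can only lower the left side, so $\EE\Tr P\gamma_z\le d$.

In terms of number operators, $N_z=\av{\cN_Q+2\cN^-}_z\le2N$. Before the beam splitter $\cN_P+\cN_Q=N$. Given $\cN_P$, the transmitted number $\cN^-$ is binomial with probability $1/2$. Jensen's inequality gives $\EE(N_z-N)^2\le\av{\cN_P}\le N$.

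A state of $d$ modes with at most $N$ particles has entropy at most $s_d=d\ln(N+1)$. Denoting restriction to the $Q$ modes by a superscript, we get $S(\Gamma)\le S(\Gamma^Q)+s_d$ and $S(\Gamma_z^Q)\le S(\Gamma_z)+s_d$. The difference $S(\Gamma^Q)-\EE S(\Gamma_z^Q)$ is the mutual information between $z$ and the $Q$ modes. By monotonicity of relative entropy~\cite{lindblad}, it is at most the mutual information between the $P$ and $Q$ modes in $\Gamma$, which is at most $2s_d$.
\end{proof}

\section{Gross-Pitaevskii reference}

\subsection{Two-fluid functional}

Define
\begin{equation}\label{Phi}
E[\phi]=\av{\phi,h\phi}+\frac g2\int|\phi|^4,\qquad\Phi[\phi]=E[\phi]+\frac{(\|\phi\|^2-N_0)^2}{2\chi}.
\end{equation}
The last term is the cost of exchanging atoms with the thermal cloud.

Write $\phi=\sqrt n\,u$ with $\|u\|=1$, and put $G=gn$. The minimum of $E$ at fixed $n$ is $E(n)=n\,e(G,\Omega)$. The minimizing $u$ form a nonempty set $\cM(G,\Omega)$. They carry angular momentum $\ell(u)=\av{u,L_zu}$ and solve $(h+G|u|^2)u=\mu(u)u$. Note that $\mu(u)$ is a rotating-frame chemical potential and includes the zero-point energy.

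For $n\le2N$ we have $0<\mu(u)\le2e\le C$. The GP equation and the Sobolev inequality then give $\|hu\|+\|u\|_\infty\le C$. Choose a constant $m$ with $\mu(u)\le m-1$ for all these minimizers. Then $E(n)$ is increasing, with slope at most $m-1$ on $[0,2N]$. A minimizer of $\Phi$ has $n\le N_0$, and stationarity in $n$ gives
\begin{equation}\label{depl}
n=N_0-\chi\mu(u).
\end{equation}
This is the depletion formula known from mean-field theory~\cite{dalfovo,stringari}.

For the lower bound we need a truncated functional. Given $M>0$, set $\psi=\phi\min\{1,\sqrt{M/g}/|\phi|\}$, so that $g|\psi|^2\le M$. Define
\begin{equation}
\tilde E[\phi]=\av{\phi,h\phi}+g\int\big(|\psi|^2|\phi|^2-\tfrac12|\psi|^4\big),\qquad R(y)=\max_{|\mu|\le m}\big(-\mu y-\tfrac12\chi\mu^2\big),
\end{equation}
and $\tilde\Phi[\phi]=\tilde E[\phi]+R(\|\phi\|^2-N_0)$. Note that $\tilde\Phi[\phi]\ge\av{\phi,h\phi}$.

\begin{lemma}\label{trunc}
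For a sufficiently large constant $M$, the functionals $\tilde E$ and $E$ have the same minimum and minimizers at each $n\le2N$. Moreover, for $\|\phi\|^2\le2N$,
\begin{equation}\label{coerc}
\tilde\Phi[\phi]\ge\min\Phi+\big(\,\big|\|\phi\|^2-N_0\big|-m\chi\big)_+ .
\end{equation}
\end{lemma}

\begin{proof}
We have $\tilde E\le E$. A normalized minimizer of $\tilde E$ solves $(h+\min\{G|u|^2,M\})u=\mu u$ with $0<\mu\le2e$. The argument above bounds $G\|u\|_\infty^2$ independently of $M$. For larger $M$ the truncation is inactive at the minimizer, which proves the first claim. For the second, $R(y)=y^2/2\chi$ when $|y|\le m\chi$, and $R$ has slope $\pm m$ outside this interval. Thus $E(n)+R(n-N_0)$ grows at rate at least one away from the interval.
\end{proof}

We fix this $M$ and take $\Lambda=2(m+M+1)$.

\subsection{Vortex-free states at weak coupling}

Uniqueness at weak coupling is known~\cite{seiringer}. We need an explicit range. Let $\eta>0$ be the axisymmetric minimizer at $\Omega=0$. Then $\cM(G,\Omega)$ consists of $\eta$ alone, up to a phase, whenever
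\begin{equation}\label{G0}
G<G_0(\Omega)=(2\pi)^{3/2}\lambda^{-1/2}(1-|\Omega|).
\end{equation}
To see this, let $\eta_0$ be the ground state of $h$, with energy $\epsilon_0$. Then $\mu(\eta)-\epsilon_0\le2[e(G,0)-\epsilon_0]\le G\int\eta_0^4<1-|\Omega|$. By positivity, $\eta$ is the unique ground state of $h+G\eta^2$ in the sector $L_z=0$. In all other sectors this operator is at least $\epsilon_0+1-|\Omega|$. The claim follows because the energy per particle equals
\[
\av{u,(h+G\eta^2)u}-\frac G2\int\eta^4+\frac G2\int(|u|^2-\eta^2)^2 .
\]

\section{Many-body thermodynamics of rotating Bose-Einstein condensates}

\subsection{Free energy}

\begin{theorem}\label{main}
In the regime of Sec.~II\,A,
\begin{equation}\label{free}
F=F_T+\min_\phi\Big\{E[\phi]+\frac{(\|\phi\|^2-N_0)^2}{2\chi}\Big\}+O(N^{1/2}).
\end{equation}
The condensate field nearly minimizes the functional and determines the density matrix in operator norm:
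\begin{equation}\label{state}
\EE\,\tilde\Phi[\phi_z]\le\min\Phi+CN^{1/2},\qquad\big\|\gamma_\Gamma-\EE\pr{\phi_z}\big\|\le CN^{1/2}.
\end{equation}
\end{theorem}

The Hartree-Fock energy of the thermal atoms is of order $gNT^{3/2}$. We therefore expect the exponent $1/2$ in Eq.~(\ref{free}) to be optimal when $T\sim N^{1/3}$.

\begin{proof}
\emph{Lower bound.} Fix $z$ and omit it from $\phi,\gamma,\alpha$. Set
\[
K(r,r')=(vf)(r-r')\psi(r)\psi(r'),\qquad V=g|\psi|^2 .
\]
Then $V\le M$ and $\int V\le2gN\le C$. Convolution with $vf$ has norm $g$, so $\left(\begin{smallmatrix}V&K\\K^\dagger&V\end{smallmatrix}\right)\ge0$ and $\|K\|\le M$.

Apply $|X|^2\ge2\,\mathrm{Re}\,\bar YX-|Y|^2$ with $Y=f(r-r')\psi(r)\psi(r')$. The interaction term in Eq.~(\ref{energy}) is then at least
\begin{equation}\label{square}
\iint vf\,|\psi\phi|\otimes|\psi\phi|-\frac12\iint vf^2\,|\psi|^2\otimes|\psi|^2+\mathrm{Re}\Tr(DK\bar D)^\dagger\alpha .
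\end{equation}

For $|\mu|\le m$ and a unit vector $\xi$ independent of $z$, define
\[
B=h-\mu+\Lambda P-\pr\xi-V .
\]
Since $h+\Lambda P\ge\Lambda$, we have $B\ge M+1$. The one-body term in Eq.~(\ref{energy}) is
\begin{equation}\label{onebody}
\Tr hD\gamma D=\Tr D(B+V)D\gamma+\mu(N_z-\|\phi\|^2)-2\Lambda\Tr P\gamma+\av{\xi,D\gamma D\xi}.
\end{equation}
Apply Lemma~\ref{quad}(a) to $DBD$, $DVD$ and $DK\bar D$. Because $D\ge1$, the min-max principle gives $\Theta(DBD)\ge\Theta(B)$. Because $\bar D^2=1+\bar P$, the trace term differs from $\Tr K^\dagger B^{-1}K$ by at most $dM^2$. Hence
\begin{equation}\label{bog}
\Tr D(B+V)D\gamma+\mathrm{Re}\Tr(DK\bar D)^\dagger\alpha-TS(\Gamma_z)\ge\Theta(B)-\tfrac14\Tr K^\dagger B^{-1}K-C .
\end{equation}
Lemma~\ref{traces} evaluates the thermal term:
\begin{equation}\label{thermal}
\Theta(B)=\Theta(B+V)-\int_0^1\Tr V\nu(B+tV)\,dt\ge F_T-\mu N_T-\tfrac12\chi\mu^2-CN^{1/2}.
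\end{equation}

For the pairing term, the resolvent identity applied twice gives $B^{-1}\le h^{-1}+C(h+1)^{-2}$. By Eq.~(\ref{dia}), the second operator contributes at most
\[
C\int\|K(\cdot,r')\|_1^2\,dr'\le CgM\|\psi\|^2\le C .
\]
For $h^{-1}$, use its kernel bound and $|\psi(r)\psi(r'')|\le\frac12(|\psi(r)|^2+|\psi(r'')|^2)$. The first identity in Eq.~(\ref{scat}) then performs one integration, with the result
\begin{equation}\label{pair}
\Tr K^\dagger B^{-1}K\le2\iint vfw\,|\psi|^2\otimes|\psi|^2+C .
\end{equation}

Each kernel $W=vf,\ vf^2,\ vfw$ has range at most $Ca$ and integral at most $g$. For $\rho=|\psi\phi|$ or $|\psi|^2$ we have $|\nabla\rho|\le2\sqrt{M/g}\,|\nabla\phi|$. Thus
\[
0\le\int W\int\rho^2-\iint W\rho\otimes\rho=\frac12\iint W(r-r')[\rho(r)-\rho(r')]^2\le Ca^2\av{\phi,h\phi}.
\]
Since $vf^2+vfw=vf$, the three double integrals combine into the interaction part of $\tilde E[\phi]$, up to this error.

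The terms containing $\mu$ in Eqs.~(\ref{onebody}) and (\ref{thermal}) sum to $\mu(N_0-\|\phi\|^2)-\frac12\chi\mu^2+\mu(N_z-N)$. For each $z$, choose the $\mu$ that attains $R(\|\phi\|^2-N_0)$. Now average over $z$, and use $F=\av H_\Gamma-TS(\Gamma)$ and Eq.~(\ref{costs}):
\begin{equation}\label{lower}
F\ge F_T+(1-Ca^2)\,\EE\tilde\Phi[\phi_z]+\av{\xi,\EE(D\gamma_zD)\xi}-CN^{1/2}.
\end{equation}

\emph{Upper bound.} Let $\phi=\sqrt n\,u$ now minimize $\Phi$, with $\mu=\mu(u)$. By Eq.~(\ref{depl}), $n\ge cN$. Put $q=1-\pr u$ and
\[
B=q(h-\mu+\Lambda P)q\ \text{ on }\mathrm{Ran}\,q,\qquad k_0(r,r')=-w(r-r')\phi(r)\phi(r'),\qquad k=(q\otimes q)k_0 .
\]
Since $\|hu\|\le C$, Lemma~\ref{traces} applies to $B+\pr u$. Removing the extra mode changes $\Theta$ and $\Tr\nu$ by $O(T\ln(2+T))$, so its conclusions hold for $B$.

By Eq.~(\ref{scat}) and Hardy's inequality, the functions $n\,w*|u|^2$, $n\,\nabla w*|u|^2$ and $n^2w^2*|u|^2$ are uniformly bounded. It follows that $k-k_0=u\otimes u_1+u_1\otimes u$ with $|u_1|\le C|u|$ and $\|h^{1/2}u_1\|\le C$. It also follows that $\|k(r,\cdot)\|\le C|u(r)|$. In the energy norm of $k_0$, all terms are $O(1)$ except the one where the gradient falls on $w$. The triangle and Young inequalities give
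\begin{equation}\label{kin}
\Tr hkk^\dagger\le\frac12\int|\nabla w|^2\int|\phi|^4+CN^{1/2}.
\end{equation}

Let $\Xi$ be the Gaussian state of Lemma~\ref{quad}(b) on the Fock space over $\mathrm{Ran}\,q$, with field $b$ and number operator $\cN$. Its density satisfies $\rho\le CN^{1/2}$. By Eq.~(\ref{depl}), $\av\cN_\Xi=N-n+O(N^{1/2})$. By Wick's theorem, the variance of $\cN$ is $\Tr\gamma(1+\gamma)+\Tr kk^\dagger\le CN$. Hence
\begin{equation}\label{var}
\av{(N-\cN-n)^2}_\Xi\le CN,\qquad p:=\mathrm{Prob}_\Xi(\cN\le N)\ge1-C/N .
\end{equation}
Condition $\Xi$ on $\cN\le N$ and place the remaining $N-\cN$ atoms in $u$. The second operation is unitary~\cite{lnss}. The result is an $N$-particle trial state $\Gamma'$.

In this representation $\hat\Psi(r)\hat\Psi(r')$ acts as
\[
\mathbf 1_{\cN\le N-2}\Big\{\hat n\,u(r)u(r')+b(r)b(r')+\sqrt{N-1-\cN}\,\big[u(r)b(r')+u(r')b(r)\big]\Big\},
\]
where $\hat n=[(N-\cN)_+(N-\cN-1)_+]^{1/2}$. Since $\Xi$ commutes with $(-1)^\cN$, the last term does not interfere with the other two. Its contribution to the interaction energy is at most $CN\|v\|_1\|\rho\|_\infty\le CN^{1/2}$.

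In the other two terms we drop the projection and replace $\hat n$ by $n$. By Eq.~(\ref{var}), the replacement changes the square root of their contribution by at most $C(N\|v\|_1)^{1/2}\le C$. Wick's theorem evaluates what remains:
\[
\frac12\iint v\,\Big(|\phi\otimes\phi+k|^2+\rho\otimes\rho+|\gamma(r,r')|^2\Big)\le\frac12\int vf^2\int|\phi|^4+CN^{1/2}.
\]
Here we used $\phi\otimes\phi+k_0=f\,\phi\otimes\phi$ and $|\gamma(r,r')|^2\le\rho(r)\rho(r')$. The right side is $O(N)$, so after enlarging $C$ it bounds $p$ times the interaction energy of $\Gamma'$.

Parity also removes the cross terms of the one-body energy. The atoms in $u$ contribute at most $\av{\phi,h\phi}+CN^{1/2}$ to $p\av H_{\Gamma'}$. Let $H_q$ be the second quantization of $qhq$, and let $\Xi_>$ be $\Xi$ conditioned on $\cN>N$. Then
\[
S(\Xi)\le pS(\Gamma')+(1-p)S(\Xi_>)+\ln2,\qquad\av{H_q}_{\Xi_>}-TS(\Xi_>)\ge\Theta(h)\ge-CT^4 .
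\]
Using $qhq\le B+\mu$ and Lemmas~\ref{traces} and~\ref{quad}(b), we obtain
\begin{align*}
p\big[\av{H_q}_{\Gamma'}-TS(\Gamma')\big]&\le\Tr h\gamma-TS(\Xi)+CT\\
&\le\Theta(B)+\mu\Tr\nu(B)+\Tr hkk^\dagger+CT\\
&\le F_T+\tfrac12\chi\mu^2+\Tr hkk^\dagger+CN^{1/2}.
\end{align*}
Add the contributions and use Eqs.~(\ref{scat}), (\ref{depl}) and (\ref{kin}). The Gibbs principle gives $pF\le F_T+\min\Phi+CN^{1/2}$. The right side is $O(N^{4/3})$, so division by $p$ costs only $O(N^{1/3})$.

Together with Eqs.~(\ref{lower}) and (\ref{coerc}), this proves Eq.~(\ref{free}) and the first part of Eq.~(\ref{state}). The second part follows because $\xi$ is arbitrary and $\EE D\gamma_zD=\gamma_\Gamma-\EE\pr{\phi_z}\ge0$.
\end{proof}

\subsection{Finite temperature vortex boundaries}

Fix any point $(G_*,\Omega_*)$ of the GP phase diagram, with minimizers $\cM_*$ and energy $e_*$. Put $n_*=G_*/g$, $\delta N=N_0-n_*$ and $\delta\Omega=\Omega-\Omega_*$. The quantities $N_0$ and $\chi$ are always evaluated at the actual $T$ and $\Omega$.

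\begin{theorem}\label{select}
(a) If $gN_0\to G_*$ and $\Omega\to\Omega_*$, the energy-norm distance from $\phi_z/\sqrt{N_0}$ to $\cM_*$ tends to zero in probability.

(b) Suppose that $\delta N=O(N^{2/3})$ and $\delta\Omega=O(N^{-1/3})$. For $u\in\cM_*$ let
\begin{equation}
\Sigma(u)=\mu(u)\,\delta N-n_*\ell(u)\,\delta\Omega-\tfrac12\chi\mu(u)^2 .
\end{equation}
Then $F=F_T+n_*e_*+\min\Sigma+o(N^{2/3})$. With probability tending to one, $\phi_z/\sqrt{N_0}$ is within $o(1)$ of some $u\in\cM_*$ for which
\[
\Sigma(u)=\min\Sigma+o(N^{2/3}),\qquad\|\phi_z\|^2=N_0-\chi\mu(u)+o(N^{2/3}).
\]
\end{theorem}

\begin{proof}
By Eq.~(\ref{state}) and Markov's inequality, $\tilde\Phi[\phi_z]\le\min\Phi+N^{3/5}$ with probability tending to one. Write such a field as $\sqrt n\,u'$ with $\|u'\|=1$. Equation~(\ref{coerc}) gives $y=n-N_0=O(N^{2/3})$, and $u'$ is bounded in energy norm.

Let $\tilde E_*$ denote $\tilde E$ at $\Omega_*$. Then $u'$ is a minimizing sequence for the $N$-independent functional $\tilde E_*[\sqrt{n_*}\,u']/n_*$. The energy space embeds compactly in $L^2$ and $L^4$, so weak limits lie in $\cM_*$. Convergence of the energies makes the convergence strong. This proves (a).

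For (b), let $\mu'$ be the derivative of $\tilde E_*[\sqrt n\,u']$ with respect to $n$ at $n_*$. It is continuous in $u'$ and equals $\mu(u')$ on $\cM_*$. The second derivative lies between $0$ and $g\int|u'|^4\le C/N$. Therefore
\begin{equation}\label{expand}
\tilde\Phi[\sqrt n\,u']=\tilde E_*[\sqrt{n_*}\,u']+\mu'\delta N-n_*\ell(u')\delta\Omega+\big[\mu'y+R(y)\big]+O(N^{1/3}).
\end{equation}
The first term is at least $n_*e_*$. Testing the definition of $R$ with $\mu'\pm t$, where $0\le t\le1/2$, gives
\begin{equation}\label{bracket}
\mu'y+R(y)\ge-\tfrac12\chi\mu'^2+t\,|y+\chi\mu'|-\tfrac12\chi t^2 .
\end{equation}
With $t=0$, and $u\in\cM_*$ nearest to $u'$, we obtain $\tilde\Phi\ge n_*e_*+\Sigma(u)-o(N^{2/3})$. Conversely, take $u'\in\cM_*$ and $y=-\chi\mu(u')$ in Eq.~(\ref{expand}). This gives $\min\Phi\le n_*e_*+\min\Sigma+O(N^{1/3})$. The two bounds prove the claims about $F$ and $\Sigma$. Equation~(\ref{bracket}), with $t$ tending slowly to zero, gives the claim about $\|\phi_z\|^2$.
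\end{proof}

Part (a) proves Stringari's rule for every vortex structure. Combined with Eq.~(\ref{G0}), it shows that the condensate is vortex-free at every fixed condensate fraction in the range
\begin{equation}
0<N_0/N<G_0(\Omega)/(gN).
\end{equation}
At fixed $|\Omega|<1$, the vortex region thus stays a finite distance in $T/T_c$ from the condensation line $N_0=0$. The limiting phase diagram has no tricritical point of the kind considered in Ref.~\cite{kdf}.

Part (b) gives the correction. Consider a level crossing, meaning that $\cM_*$ consists of two structures $A$ and $B$, on each of which $(\ell,\mu)$ is constant, with $\Delta\ell=\ell_B-\ell_A>0$. Put $\Delta\mu=\mu_B-\mu_A$ and $\mu_{AB}=(\mu_A+\mu_B)/2$. Then
\[
\Sigma_B-\Sigma_A=\Delta\mu\,(\delta N-\chi\mu_{AB})-n_*\Delta\ell\,\delta\Omega .
\]
The Gibbs state therefore switches from $A$ to $B$ at
\begin{equation}\label{boundary}
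\Omega=\Omega_*+\frac{\Delta\mu}{\Delta\ell}\,\frac{N_0-\chi\mu_{AB}-n_*}{n_*}+o(N^{-1/3}).
\end{equation}
Precisely, $B$ is selected when $\Omega$ exceeds the explicit terms by $\varepsilon N^{-1/3}$, and $A$ is selected when it falls short by that amount, for any fixed $\varepsilon>0$.

The GP boundary $\Omega_{\rm GP}(G)$ has slope $d\Omega_{\rm GP}/d\ln G=\Delta\mu/\Delta\ell$. Equation~(\ref{boundary}) is thus the GP boundary evaluated at the atom number $N_0-\chi\mu_{AB}$. As $T\to0$ it joins the mean-field boundary, so quantum fluctuations contribute nothing through order $N^{-1/3}$.

Now fix $\Omega=\Omega_*$, and suppose that $\Delta\mu\ne0$ and that $n_*/N$ stays below a constant smaller than one. Solving $N_T+\chi\mu_{AB}=N-n_*+o(N^{2/3})$ gives the transition temperature
\begin{equation}\label{Tv}
\boxed{\;T_v=\Big[\frac{\lambda(1-\Omega^2)(N-n_*)}{\zeta(3)}\Big]^{1/3}-\frac{\zeta(2)}{6\zeta(3)}\,(\mu_A+\mu_B)+o(1).\;}
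\end{equation}
The first term is Stringari's result, and the second is always negative. Across the transition, the condensate number $\|\phi_z\|^2$ jumps by $-\chi\Delta\mu+o(N^{2/3})$.

The cancellation argument of Ref.~\cite{stringari} uses $\Delta\mu\approx\frac35\Omega$ for the first vortex in the Thomas-Fermi regime. That is the laboratory-frame value. Equilibrium with a co-rotating cloud involves the rotating-frame value $\frac35\Omega-\Omega=-\frac25\Omega$. Wherever $\Omega_{\rm GP}$ decreases with $G$, the condensate therefore \emph{grows} when the vortex enters, and the finite temperature boundary lies \emph{above} the zero temperature one. This decrease is found in the weak- and strong-coupling formulas and in GP computations~\cite{stringari,kdf}. We do not prove it in general, and Eqs.~(\ref{boundary}) and (\ref{Tv}) do not depend on it.

\subsection{Apparent reduction of the critical rotation frequency}

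In Ref.~\cite{kdf}, the mean-field transitions are located with the internal energy. The transitions with fluctuations are located with a different quantity, Eq.~(8) of that work:
\begin{equation}\label{est}
F_{\rm est}=N\mu_N-\tfrac23\av U .
\end{equation}
Here $\av U$ is the total trap energy and $\mu_N$ is the many-body chemical potential. This is the Euler relation of a trapped fluid in the thermodynamic limit~\cite{romero}. Theorem~\ref{main} is accurate enough to test it at order $N$, the order of a vortex energy. We define $\mu_N=[F(N+j)-F(N)]/j$ at fixed $a$ and $T$, with $N^{1/2}\ll j\ll N$.

For a normalized stationary GP state, write $\tau=\frac12\|\nabla u\|^2$ and $I=\frac G2\int|u|^4$, and let $e$ be its energy per particle. Then $\mu=e+I$. Dilations preserve $\ell$, so they give the usual virial identity. Hence
\begin{equation}\label{virial}
2\tau-2\av{u,Uu}+3I=0,\qquad\mu-\tfrac23\av{u,Uu}=e-\tfrac23\tau .
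\end{equation}
In particular, $e$, $\ell$ and $\mu$ determine $\tau$ and $\av{u,Uu}$.

\begin{theorem}\label{obs}
Fix $\Omega$, let $gN_0\to G$, and suppose that all $u\in\cM(G,\Omega)$ share the same $\ell$ and $\mu$. Then $\mu_N\to\mu$, and
\begin{align}
\av{L_z}&=-\partial_\Omega F_T+N_0\ell+\frac{2\Omega}{1-\Omega^2}\,\mu N_T+o(N),\label{Lz}\\
F_{\rm est}&=F-\frac23N_0\tau+\frac{2\Omega^2}{3(1-\Omega^2)}\,(F_T-\mu N_T)+o(N).\label{bias}
\end{align}
\end{theorem}

\begin{proof}
Let $t$ stand for $\Omega$ or $\kappa$. The function $\min\Phi$ is locally Lipschitz in $t$. Almost everywhere, its derivative is the partial derivative of $\Phi$ at a minimizer. By Eq.~(\ref{depl}) this is
\[
n\av{u,(\partial_th)u}-\mu(u)\,\partial_tN_T+O(N^{2/3}).
\]
In any shrinking parameter window the minimizers approach $\cM(G,\Omega)$ uniformly, by the compactness used in Theorem~\ref{select}.

The exact $F$ is concave in $t$, so $\partial_tF$ lies between its forward and backward difference quotients with step $\delta$. Theorem~\ref{main} and $\partial_t^2F_T=O(N^{4/3})$ determine both quotients up to $o(N)+O(N^{1/2}/\delta+N^{4/3}\delta)$. The choice $\delta=N^{-5/12}$ makes this $o(N)$. Taking $t=\Omega$ gives Eq.~(\ref{Lz}). Taking $t=\kappa$ gives
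\[
\av U=N_0\av{u,Uu}-\Big(\frac12+\frac1{1-\Omega^2}\Big)(F_T-\mu N_T)+o(N).
\]
Similarly $\partial_{N_0}\min\Phi=\mu+o(1)$, so $\mu_N=\mu+o(1)+O(N^{1/2}/j)$. Insert these results into Eq.~(\ref{est}), and use Eq.~(\ref{virial}) and $F=F_T+N_0e+o(N)$. This gives Eq.~(\ref{bias}).
\end{proof}

The estimator thus omits two thirds of the condensate kinetic energy at every temperature considered. In the Thomas-Fermi regime this is a small part of the total energy but a large part of the cost of a vortex.

Theorem~\ref{obs} concerns equilibrium, whereas a simulation also follows metastable branches. Equation~(\ref{virial}), however, holds on every GP branch. We can therefore find where the estimator places the transition when there are no fluctuations at all.

Let $\Omega_1(G)$ be the laboratory-frame energy per particle of a centered, singly quantized vortex, measured from the vortex-free state. The two branches truly cross at $\Omega=\Omega_1$. The Hellmann-Feynman theorem gives $\Delta I=G\Omega_1'$, and the virial identity then gives $\Delta\tau=\frac12\Omega_1-\frac54G\Omega_1'$. The estimator curves cross at
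\begin{equation}\label{false}
\Omega_{\rm est}=\Omega_1-\tfrac23\Delta\tau=\tfrac23\Omega_1+\tfrac56\,G\,\Omega_1'(G).
\end{equation}
This is exact within GP theory. Even as $G\to0$, it gives $2/3$ instead of the correct value $1$.

To estimate its size we use the Thomas-Fermi approximation~\cite{lundh},
\[
\Omega_1\approx\frac{5\mathcal L}{2R_\perp^2},\qquad\mathcal L=\ln(0.67R_\perp^2),\qquad R_\perp^2=\Big(\frac{15\lambda G}{4\pi}\Big)^{2/5}.
\]
Equation~(\ref{false}) becomes $\Omega_{\rm est}/\Omega_1\approx(1+1/\mathcal L)/3$. Table~\ref{tab} compares this with the reported reduction. The bias alone is large enough to account for it at both couplings. It also survives as $T\to0$, which explains why the simulated boundary did not appear to approach the mean-field point.

\begin{table}[h]
\caption{\label{tab}Ratio of the apparent first-vortex frequency to the mean-field one, for $N=6000$ and $\lambda^2=5$. The third column evaluates Eq.~(\ref{false}) in the Thomas-Fermi approximation, with no fluctuations and no fitted parameter. The last column uses the $T=5$ and mean-field entries of Tables I and II of Ref.~\cite{kdf}.}
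\begin{ruledtabular}
\begin{tabular}{cccc}
$g$&$\mathcal L$&Estimator bias alone&Reported\\ \hline
0.413&3.12&0.44&$0.12/0.24=0.50$\\
0.0413&2.20&0.49&$0.23/0.43=0.53$
\end{tabular}
\end{ruledtabular}
\end{table}

\section{Conclusion}

We have determined the free energy of the rotating dilute Bose gas up to $O(N^{1/2})$, uniformly from zero temperature to any fixed fraction of the critical temperature. The result establishes Stringari's phase diagram at leading order and adds the correction in Eq.~(\ref{Tv}). In this limit fluctuations produce no finite reduction of the critical rotation frequency at low temperature. The estimator in Eq.~(\ref{est}) does produce one, of about the size reported in Ref.~\cite{kdf}.

The theorems are asymptotic at bounded $Na$, and we have not tracked their constants. They do not certify numerical values at $N=6000$, and Table~\ref{tab} is an approximate comparison. Hard-core potentials and the narrow critical window $N_0=o(N)$ are not covered. Complex Langevin sampling with an unbiased free energy, obtained for example by thermodynamic integration, could test how quickly Eqs.~(\ref{Tv}) and (\ref{Lz}) are approached.

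\end{document}
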